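\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}
\newcommand{\del}{\mathsf d}\newcommand{\kk}{\mathsf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}

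\begin{document}

\begin{center}
{\bf\large Interacting particle systems with quasi-homogeneous initial states\\
and the universality of sub-fractional Brownian motion}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For independent particles on the line, Bojdecki, Gorostiza and Talarczyk found that occupation time fluctuations keep a memory of the initial state: the limit is a sub-fractional Brownian motion plus an independent process produced by the initial randomness. We prove that the same law governs nearest-neighbour Kawasaki dynamics on $\Z$ with an arbitrary finite-range interaction, at every temperature. No gradient condition, monotonicity, duality or product invariant measure is assumed. The initial state may be deterministic. It is only required that particle numbers in intervals deviate from a constant density by at most the Poisson order. We also obtain the Edwards--Wilkinson limit of the height function and the predicted limit laws of the current and of a tagged particle. The main step is to show that, at time $t$, the relative entropy with respect to equilibrium in a window of length $\sqrt t$ is bounded uniformly in $t$.
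\end{abstract}

\section{Introduction}

Bojdecki, Gorostiza and Talarczyk \cite{BGT} considered independent stable particles on the line, started with $n_j$ particles in $[j,j+1)$, where the $n_j$ are i.i.d. For Brownian particles their theorem says that the occupation time up to time $Tt$, centered and divided by $T^{3/4}$, converges to a multiple of
\begin{equation}\label{bgt}
\sqrt{En_0}\,\zeta+\sqrt{{\rm Var}\,n_0}\,\vartheta .
\end{equation}
Here $\zeta$ is the sub-fractional Brownian motion \cite{BGT0} with parameter $3/4$, and $\vartheta$ is an independent Gaussian process. A Poisson initial state gives fractional Brownian motion, and a deterministic one gives $\zeta$ alone. The proof writes the occupation time as a sum of independent terms.

This raises the question whether \eqref{bgt} comes from independence or is a general law of one-dimensional diffusive systems. For an interacting system $(\eta_t)$ and a local observable $V$, for instance $V(\eta)=\eta(0)$, the process to be studied is
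\begin{equation}\label{XT}
X_T(t)=T^{-3/4}\int_0^{Tt}\big(V(\eta_s)-EV(\eta_s)\big)\,ds,\qquad t\ge0 .
\end{equation}

In equilibrium the limit is fractional Brownian motion. See \cite{K,S} for symmetric simple exclusion and \cite{GJ,GYZ} for exclusion with speed change. Out of equilibrium, occupation times have been treated for symmetric and weakly asymmetric simple exclusion \cite{EFX,FX,XZ}. The general approach to non-equilibrium fluctuations is the relative entropy method \cite{CY,JM,LS}. These papers deal with gradient models and product reference measures, and they need the initial entropy to be much smaller than the volume. A deterministic configuration has entropy proportional to the volume. For general one-dimensional systems, the dependence of tagged particle fluctuations on the initial state has been predicted by macroscopic fluctuation theory \cite{KMS,BJC}.

In this paper we prove that \eqref{bgt} holds for all reversible lattice gases on $\Z$ with nearest-neighbour exchanges, positive local rates and a finite-range potential. The mean $En_0$ is replaced by the compressibility, and ${\rm Var}\,n_0$ by the variance per site of the initial state. More precisely, after subtraction of an explicit linear functional of the initial configuration, the occupation time converges to sub-fractional Brownian motion conditionally on that configuration. We also prove the predictions of \cite{KMS,BJC} for these systems, in the form of limit laws. To our knowledge, no fluctuation theorem from deterministic initial states has been published for general non-gradient lattice gases, even with product invariant measures.

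The proof rests on the fact that the dynamics brings the entropy in a diffusive window down to order one (Theorem \ref{th:est}). We bound the entropy dissipation by the size of the height function. We then bound the growth of the height function by a small multiple of the dissipation, and iterate over scales.

Several ideas are borrowed. Localized entropy production goes back to Holley and Stroock \cite{HS} and Fritz \cite{F}. Our interpolation inequality is modelled on the HWI inequality \cite{OV} and the two-scale method \cite{GOVW}, and the iteration follows the pattern of large-scale regularity in homogenization \cite{AL}. We use Varadhan's non-gradient method \cite{FUY,VY} and a non-stationary form of the Lyons--Zheng decomposition \cite{LZ}. Occupation times are reduced to block averages as in \cite{GJ}. The site deletion in Section 3.3 is a lattice version of Widom's insertion \cite{W}; gradient currents for one-dimensional Gibbs measures were constructed by Nagahata \cite{N}.

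We use the following notation.

A function of $\eta\in\{0,1\}^\Z$ is \emph{local} if it depends on finitely many sites.

$\eta^x$: the configuration $\eta$ with $\eta(x)$ and $\eta(x+1)$ exchanged.

$\pi_xf(\eta)=f(\eta^x)-f(\eta)$ and $\xi_x=\eta(x)-\eta(x+1)$.

$\tau_xf(\eta)=f(\eta(\cdot+x))$. For local $F$ the sum $\Gamma_F=\sum_y\tau_yF$ is formal, but $\pi_x\Gamma_F$ is a local function.

$\nabla\varphi(x)=\varphi(x)-\varphi(x-1)$.

$\Ent(\mu|\nu)$: relative entropy.

$\Rightarrow_f$: convergence of finite-dimensional distributions.

$\Rightarrow_q$: the same convergence conditionally on $\eta_0$. That is, the conditional characteristic functions given $\eta_0$ converge in probability to the characteristic functions of the limit.

Constants $C$ may depend on the model, the density, the bound in \eqref{Q}, and the observable and the space-time points under consideration. Dependence on small parameters is indicated, as in $C(\delta)$.

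The model and the theorems are in Section 2, and the proofs are in Section 3.

\section{Results}

Let $U$ (the potential) and $c>0$ (the rate) be local functions satisfying detailed balance,
\begin{equation}\label{db}
c(\eta^0)=c(\eta)\exp\{\pi_0\Gamma_U(\eta)\}.
\end{equation}
Put $c_x=\tau_xc$. The particle system is the Markov process $(\eta_t)$ on $\{0,1\}^\Z$ with generator
\[
Lf=\sum_{x\in\Z}c_x\,\pi_xf .
\]
For $u\in[0,1]$ let $\nu_u$ be the Gibbs measure for the energy $\Gamma_U$, with the chemical potential that gives density $u$. We write $\av{V}_u=\bar V(u)=\int V d\nu_u$. For $0<u<1$ the compressibility and the diffusion coefficient are
\[
\chi(u)=\sum_x{\rm Cov}_{\nu_u}(\eta(0),\eta(x)),\qquad
D(u)=\frac1{2\chi(u)}\inf_{F\ \rm local}\av{c\,(\xi_0+\pi_0\Gamma_F)^2}_u .
\]
Fix $\rho\in(0,1)$ and put $\chi=\chi(\rho)$, $D=D(\rho)$. Both are positive. Let $p_t(x)=(4\pi Dt)^{-1/2}e^{-x^2/4Dt}$ and $\cT_t\varphi=p_t*\varphi$.

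Let $J_t(x)$ be the net number of jumps from $x$ to $x+1$ up to time $t$. The height function is defined by
\[
h_t(0)=-J_t(0),\qquad \nabla h_t(x)=\eta_t(x)-\rho ,
\]
so that $h_t(x)=h_0(x)-J_t(x)$. Its rescaled version is $h^T_t(x)=T^{-1/4}h_{Tt}(\lfloor\sqrt T x\rfloor)$, $x\in\R$.

We denote by $\cQ$ the class of initial configurations $\eta_0$, random or not, such that
\begin{equation}\label{Q}
\sup_{x\in\Z,\ n\ge1}\ \frac1n\,E\Big(\sum_{y=x+1}^{x+n}(\eta_0(y)-\rho)\Big)^2<\infty .
\end{equation}
In some statements we also assume that, for some $\sigma\ge0$ and a two-sided standard Brownian motion $\mathsf b$,
\begin{equation}\label{clt}
h^T_0\Rightarrow_f\sigma\mathsf b\qquad\text{as }T\to\infty .
\end{equation}

\begin{remark}{\rm
(a) Every local $U$ is allowed. One may take, for example, $c=\min(1,e^{-\pi_0\Gamma_U})$. The case $U=0$ gives the exclusion processes with speed change.

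(b) The lattice version of the initial states of \cite{BGT} is the following. Divide $\Z$ into cells of length $k$ and put $n_j$ particles in the $j$-th cell, with $n_j$ i.i.d.\ and arbitrary positions inside the cells. Then \eqref{Q} and \eqref{clt} hold with $\rho=En_0/k$ and $\sigma^2={\rm Var}\,n_0/k$.

(c) Any deterministic configuration with bounded $h_0$, periodic or not, satisfies both conditions with $\sigma=0$. The Gibbs measure of density $\rho$ for another finite-range potential satisfies them with $\sigma^2$ equal to its compressibility. This covers a sudden change of temperature.}
\end{remark}

Let $\zeta$ and $\vartheta$ be independent centered continuous Gaussian processes with covariances
\begin{align}
E\zeta_s\zeta_t&=s^{3/2}+t^{3/2}-\tfrac12\big((s+t)^{3/2}+|s-t|^{3/2}\big),\label{zeta}\\
E\vartheta_s\vartheta_t&=\tfrac12\big((s+t)^{3/2}-s^{3/2}-t^{3/2}\big).\label{theta}
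\end{align}
For a local function $V$ put
\[
A_T(t)=T^{-3/4}\!\int_0^{Tt}\!\big(V(\eta_s)-\bar V(\rho)\big)ds,\qquad
B_T(t)=T^{-3/4}\!\int_0^{Tt}\sum_{y\in\Z}p_s(y)(\eta_0(y)-\rho)\,ds .
\]
Thus $X_T=A_T-EA_T$, and $B_T$ depends on $\eta_0$ only.

\begin{theorem}\label{th:occ}
Let $\eta_0\in\cQ$ and $K=\big(4/(3\sqrt{\pi D})\big)^{1/2}$.

(a) The family $(A_T)_{T\ge1}$ is tight in $C([0,\infty))$, and
\[
A_T-\bar V'(\rho)B_T\Rightarrow_q K\bar V'(\rho)\sqrt\chi\,\zeta .
\]

(b) If \eqref{clt} holds, then $X_T$ and $A_T$ converge in law in $C([0,\infty))$ to
\[
K\bar V'(\rho)\big(\sqrt\chi\,\zeta+\sigma\vartheta\big).
\]
\end{theorem}

Let $\mathsf x_t$ be the position at time $t$ of the particle which is initially the leftmost one in $[1,\infty)$. Particles keep their order.

\begin{theorem}\label{th:ew}
Let $\eta_0\in\cQ$.

(a) The fields $Z_T(t,x)=h^T_t(x)-\cT_th^T_0(x)$ satisfy $Z_T\Rightarrow_qZ$, where $Z$ is centered Gaussian with
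\begin{equation}\label{covZ}
EZ(t,x)Z(s,y)=2D\chi\int_0^{s\wedge t}p_{t+s-2r}(x-y)\,dr .
\end{equation}
This is the solution of the Edwards--Wilkinson equation $\partial_tZ=D\partial_x^2Z+\sqrt{2D\chi}\,\dot W$ with $Z(0,\cdot)=0$.

(b) If \eqref{clt} holds, then the finite-dimensional distributions of $T^{-1/4}J_{Tt}(0)$ and of $T^{-1/4}\rho\,\mathsf x_{Tt}$ converge to those of the centered Gaussian process with covariance
\begin{equation}\label{covJ}
\sqrt{D/\pi}\,\Big(\chi\big(\sqrt{t+s}-\sqrt{|t-s|}\big)+\sigma^2\big(\sqrt t+\sqrt s-\sqrt{t+s}\big)\Big).
\end{equation}
\end{theorem}

\begin{remark}{\rm
(a) Suppose $\bar V'(\rho)\ne0$. The limit in Theorem \ref{th:occ}(b) is a sub-fractional Brownian motion if $\sigma=0$, and a fractional Brownian motion if $\sigma^2=\chi$. In the latter case the constant agrees with the equilibrium one in \cite{GYZ}.

(b) Gaussian characteristic functions do not vanish. So if $\bar V'(\rho)\neq0$, Theorem \ref{th:occ}(a) shows that $A_T$ converges in law if and only if the finite-dimensional distributions of $B_T$ converge. Within $\cQ$, the process $B_T$ is all that is remembered of the initial state.

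(c) At $s=t$, the values of \eqref{covJ} for $\sigma^2=\chi$ and $\sigma=0$ have ratio $\sqrt2$, as predicted in \cite{KMS}. The affine dependence on $\sigma^2$ was predicted in \cite{BJC}.

(d) We prove convergence in law, not convergence of variances. We do not treat non-constant macroscopic densities or higher dimensions.}
\end{remark}

Both theorems depend on the following estimates. Let $\cH_R$ be the relative entropy, with respect to $\nu_\rho$, of the law of $(\eta_{R^2}(x))_{|x|\le R}$ given $\eta_0$.

\begin{theorem}\label{th:est}
If $\eta_0\in\cQ$, then for all $t,R\ge0$ and $x,y\in\Z$,
\[
EJ_t(x)^2\le C\sqrt t,\qquad E\cH_R\le C,\qquad E(h_t(x)-h_t(y))^2\le C|x-y| .
\]
\end{theorem}

\section{Proofs}

\subsection{Auxiliary facts related to Gibbs measures}

After a translation of $U$, choose $r\ge1$ so that $U$ depends on $\eta(0),\dots,\eta(r)$, and $c$ and $\pi_0\Gamma_U$ depend on the sites in $[-r,r]$. We may enlarge $r$ when convenient.

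For $z=(z_0,z_1)\in[0,\infty)^2\setminus\{0\}$ the transfer matrix is indexed by words $\beta=\beta_1\dots\beta_r\in\{0,1\}^r$. Its entries are
\[
A_z(\beta,\beta_2\dots\beta_ri)=z_{\beta_1}e^{-U(\beta i)},\qquad i=0,1,
\]
and zero otherwise. It has a simple dominant eigenvalue $\lambda(z)>0$, with a right eigenvector $\mathsf r_z\ge0$ and a strictly positive left eigenvector $\mathsf v_z$. For $z_0z_1>0$ this is the Perron--Frobenius theorem. For $z_0z_1=0$ the graph of $A_z$ has only one cycle, a loop from which every word can be reached, and the same conclusion follows. Let $\mathsf l_z$ be the dominant right eigenvector of the mirror-image matrix, in which words are read from right to left. We normalize the eigenvectors to have sum one. All these objects are smooth in $z$, up to the boundary.

The stationary Markov chain associated with $A_z$ is $\nu_{u(z)}$, where $u(z)$ is a smooth function of $z_1/(z_0+z_1)\in[0,1]$ with positive derivative. For words $\alpha,\beta$ of length $r$,
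\begin{equation}\label{tm}
\nu_{u(z)}(\alpha\beta)\ \text{ is proportional to }\ \mathsf l_z(\alpha)\,e^{-U^*(\alpha\beta)}\,\mathsf r_z(\beta),
\end{equation}
where $U^*(\alpha\beta)$ is the sum of $U$ over the $r$ subwords of $\alpha\beta$ of length $r+1$.

We list the standard consequences of this representation that we need. Below, $B$ is a finite interval, $\alpha$ a configuration on $B$, and $S_B$ the number of particles in $B$.

\medskip
(G1) For local $V$, the function $\bar V$ is smooth on $[0,1]$ and $\chi(u)\bar V'(u)=\sum_y{\rm Cov}_{\nu_u}(V,\eta(y))$. Correlations decay exponentially, uniformly in $u$, and $\chi(u)\ge C^{-1}u(1-u)$. In particular $\sup_uD(u)<\infty$.

(G2) $C^{-1}\nu_u(\alpha)\le\nu_u(\alpha\,|\,\eta_{B^c})\le C\nu_u(\alpha)$ and $\nu_\rho(\alpha)\ge e^{-C|B|}$.

(G3) Let $u\in[\rho/2,(1+\rho)/2]$. By the local limit theorem for finite Markov chains, $\nu_u(S_B=k\,|\,\eta_{B^c})$ is at most $C|B|^{-1/2}$ for all integers $k$, and at least $C^{-1}|B|^{-1/2}$ if $k=u|B|$. Moreover,
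\[
\log\frac{\nu_u(\alpha)}{\nu_\rho(\alpha)}\le C+C|u-\rho|\,\big|S_B(\alpha)-\rho|B|\big|,\qquad
\Big\langle\exp\frac{(S_B-\rho|B|)^2}{C|B|}\Big\rangle_\rho\le C .
\]

We quote two deeper results. They were proved under strong mixing conditions, which on $\Z$ hold for every finite-range potential, uniformly in the chemical potential.

\medskip
(LS) \emph{Logarithmic Sobolev inequality} \cite{Y,CMR}. Let $\kappa$ be the canonical Gibbs measure on $B$, with any boundary condition and any number of particles. For every probability density $f$,
\[
\Ent(f\kappa|\kappa)\le C|B|^2\sum_{x:\ x,x+1\in B}\kappa\big((\pi_x\sqrt f)^2\big).
\]

(CF) \emph{Closed forms} (\cite{VY}; for $U=0$, \cite[Theorem 4.1]{FUY}). Let $0<u<1$, and let $\cG_u$ be the closure in $L^2(\nu_u)$ of $\{\pi_0\Gamma_F:F\text{ local}\}$. Let $\omega\in L^2(\nu_u)$ satisfy $\omega(\eta^0)=-\omega(\eta)$. Call $\omega$ \emph{closed} if, for almost every $\eta$, we have $\sum_{i=1}^n\tau_{x_i}\omega(\eta^{(i-1)})=0$ along every path $\eta^{(0)}=\eta$, $\eta^{(i)}=(\eta^{(i-1)})^{x_i}$ with $\eta^{(n)}=\eta$. Every closed $\omega$ belongs to $\R\xi_0+\cG_u$.

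\subsection{Scheme of proofs}

Functions of $\eta$ are also functions of $h$. The exchange at $x$ acts on heights by the involution $h\mapsto h^x$ which subtracts $\xi_x$ from $h(x)$, and we extend $\pi_x$ accordingly. A function $g$ is \emph{$x$-odd} if $g(h^x)=-g(h)$. A sum $\sum_xc_xg_x$ with each $g_x$ $x$-odd is called a \emph{divergence}, with \emph{coefficients} $g_x$. For functions of $\eta$, \eqref{db} gives
\begin{equation}\label{ibp}
\av{c_xgf}_u=-\tfrac12\av{c_xg\,\pi_xf}_u\qquad\text{if $g$ is $x$-odd}.
\end{equation}

Divergences are controlled by a Fisher information. Fix the initial configuration and let $\mu=\mu_s$ be the law of $h_s$. Let $\mathsf m_x=c_x\mu$, let $\mathsf m_x^*$ be its image under $h\mapsto h^x$, and define
\[
a_x=\frac{d(\mathsf m_x-\mathsf m_x^*)}{d(\mathsf m_x+\mathsf m_x^*)},\qquad I_x=\mu(c_xa_x^2),\qquad
w(x)=e^{-|x|/R},\qquad \cI_R(s)=\sum_xw(x)I_x .
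\]
We take a jointly measurable version of $a_x$ which is $x$-odd, with $|a_x|\le1$. If $g$ is $x$-odd, then $\mu(c_xg)=\mu(c_xga_x)$. Hence
\begin{equation}\label{var}
I_x=\sup\{\mu(c_x(2g-g^2)):\ g\text{ bounded, $x$-odd, depending on finitely many heights}\}.
\end{equation}
For any $f$, the function $g\,(f+\frac12\pi_xf)$ is again $x$-odd. So, with $\|\cdot\|$ the norm of $L^2(\mu)$,
\begin{equation}\label{static}
|\mu(c_xgf)|\le C\big(I_x^{1/2}\|gf\|+\sup|g\,\pi_xf|\big).
\end{equation}

There is a similar bound for time integrals. When $\eta_0$ is random, $a_x$ and $\cI_R$ are always computed conditionally on $\eta_0$.

\begin{lemma}\label{l:fb}
Let $g_x(s,\eta)$ be $x$-odd, with $\sum_x\sup|g_x|<\infty$. Put
\[
G=\int_{t_1}^{t_2}\sum_x(c_xg_x)(s,\eta_s)\,ds,\quad
\cA=\int_{t_1}^{t_2}\cI_R(s)\,ds,\quad
\cB=\int_{t_1}^{t_2}\sum_x\frac{(c_xg_x^2)(s,\eta_s)}{w(x)}\,ds .
\]
Then $E|G|\le(1+\sqrt{E\cA})(E\cB)^{1/2}$ and $\|G\|_2\le(1+\sqrt{E\cA})\|\cB\|_\infty^{1/2}$.
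\end{lemma}

\pf Condition on $\eta_0$ and put $\psi_x=g_x(1-a_x^2)$. Let $S$ be the sum of $\psi_x(s,h_{s-})$ over all exchanges $(x,s)$ with $t_1<s\le t_2$. Its compensator is $\int\sum_xc_xg_x(1-a_x^2)\,ds$.

The state just after an exchange at $x$ has intensity measure $\mathsf m_x^*\,ds$. On $\{\psi_x\ne0\}$ this measure equals $c_x\frac{1-a_x}{1+a_x}\mu_s\,ds$. Also $\psi_x(s,h_{s-})=-\psi_x(s,h_s)$. By the Markov property, the compensator of $S$ in the backward filtration is therefore $-\int\sum_xc_xg_x(1-a_x)^2\,ds$.

Let $\cM$ and $\cM^*$ be $S$ minus its forward and its backward compensator. The second moment of each is the expected sum of the squared jumps, which is at most $E\cB$. Subtracting gives
\[
G=\tfrac12(\cM^*-\cM)+\int_{t_1}^{t_2}\sum_xc_xg_xa_x\,ds .
\]
The last term is bounded by $\cB^{1/2}(\int\sum_xw(x)c_xa_x^2\,ds)^{1/2}$, and the integral here has mean $E\cA$.\eop

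In Section 3.3 we write local functions, and then the current, as hydrodynamic terms plus divergences. In Section 3.4 we bound $\int\cI_R$ by second moments of the heights. In Section 3.5 we bound the growth of these moments by an arbitrarily small multiple of $\int\cI_R$. The two bounds together give Theorem \ref{th:est}, and Lemma \ref{l:fb} then gives the limit theorems.

\subsection{Two decompositions}

Let $\del_x\eta$ be $\eta$ with the site $x$ deleted: $(\del_x\eta)(y)$ equals $\eta(y)$ for $y<x$ and $\eta(y+1)$ for $y\ge x$. For $i=0,1$ define the local functions
\[
q_i(\eta)={\bf1}_{\{\eta(0)=i\}}\exp\Big\{\sum_{y=-n}^{n}\tau_yU(\eta)-\sum_{y=-n}^{n-1}\tau_yU(\del_0\eta)\Big\},
\]
which do not depend on $n\ge r$. Since $\del_x(\eta^x)=\del_{x+1}\eta$, condition \eqref{db} gives, for every local $f$,
\begin{equation}\label{move}
\tau_xq_i\cdot(f\circ\del_x)-\tau_{x+1}q_i\cdot(f\circ\del_{x+1})
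=-c_x\pi_x\big(c_x^{-1}\tau_xq_i\cdot(f\circ\del_x)\big).
\end{equation}
The right side is a divergence whose only coefficient is bounded by $C\sup|f|$. The factor $q_1$ cancels the energy of the deleted site, so the transfer matrix representation gives
\begin{equation}\label{ins}
\av{q_1\cdot(f\circ\del_0)}_u=\bar q_1(u)\av f_u,\qquad \bar q_1(u(z))=z_1/\lambda(z).
\end{equation}

For an integer $\ell\ge1$ put $u_\ell(y)=\ell^{-1}\sum_{x=y+1}^{y+\ell}\eta(x)$. A local function, depending on $\ell$, is called \emph{negligible} if it has the form
\begin{equation}\label{negl}
\sum_{|x|\le C\ell}c_xg_x+O(1/\ell),\qquad g_x\text{ local and $x$-odd},\quad |g_x|\le C,
\end{equation}
with all bounds uniform in $\eta$ and $\ell$.

\begin{lemma}\label{l:rep}
For every local $V$, the function $\tau_yV-\bar V(u_\ell(0))$ is negligible, uniformly in $|y|\le\ell$.
\end{lemma}

\pf We begin with a domination principle: \emph{if $f$ is local, $|f|\le f'$ and $f'$ is negligible, then $f$ is negligible.} To see this, consider functions of the sites in a sufficiently large finite interval. Those of the form \eqref{negl}, with a given constant $C$, form a compact convex set. By \eqref{ibp} its support function in $L^2(\nu_\rho)$ is
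\[
\phi\mapsto C\Big\langle\tfrac12\sum_{|x|\le C\ell}c_x|\pi_x\phi|+|\phi|/\ell\Big\rangle_\rho .
\]
This does not increase when $\phi$ is replaced by $|\phi|$, and $\av{f\phi}_\rho\le\av{f'|\phi|}_\rho$. The principle follows.

Call a local function $\Theta$ \emph{slow} if $|\Theta|\le C$ and $|\Theta\circ\del_x-\Theta|\le C/\ell$ for all $x$. An average of $\ell$ consecutive translates of a fixed local function is slow, and so is a smooth function of finitely many slow functions. Write $f\approx f'$ if $(f-f')\Theta$ is negligible for every slow $\Theta$, with constants that depend on $\Theta$ only through its two bounds. This relation is preserved under multiplication by slow functions. Consequently, if $\Theta\approx\Theta'$ are slow vectors and $\Psi$ is smooth, then $\Psi(\Theta)\approx\Psi(\Theta')$, because the difference is $\Theta-\Theta'$ times a slow vector.

Summing \eqref{move}, applied to $f\Theta$, we get for bounded local $f$
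\begin{equation}\label{move2}
\tau_xq_i\cdot(f\circ\del_x)\approx\tau_yq_i\cdot(f\circ\del_y),\qquad |x|,|y|\le C\ell .
\end{equation}
Enlarge $r$ so that $V$ depends on the sites in $[1-r,r]$. Define the slow vectors $z=(z_0,z_1)$ and $z'$ by
\[
z_i=\frac1\ell\sum_{y=r+1}^{r+\ell}\tau_yq_i,\qquad z'=\tau_{-2r-\ell}\,z .
\]
They take values in a compact convex set not containing $0$. By \eqref{move2} with $f=1$, we have $\tau_yz\approx z$ for $|y|\le C\ell$.

For words $\alpha,\beta$ of length $r$ let $\mathsf X(\alpha,\beta)=e^{U^*(\alpha\beta)}{\bf1}\{\eta_{[1-r,r]}=\alpha\beta\}$. Splitting according to the value $i$ of $\eta(r+1)$ gives the identity
\[
\mathsf X(\alpha,\beta)=\sum_{i=0,1}e^{-U(\beta i)}\,\tau_1q_{\beta_1}\cdot\big(\mathsf X(\alpha,\beta_2\dots\beta_ri)\circ\del_1\big).
\]
By \eqref{move2} we may move the deleted site from $1$ to any $y\in(r,r+\ell]$, where the deletion does not affect $\mathsf X$. Averaging over $y$, we obtain
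\begin{equation}\label{eig}
(1-A_z)\mathsf X(\alpha,\cdot)\approx0 .
\end{equation}

Let $\Pi_z$ be the spectral projection of $A_z$ onto $\mathsf r_z$. Let $\psi\in[0,1]$ be a smooth function of $\lambda(z)$ that equals one near $\lambda=1$. Choose its support so small that on it all other eigenvalues of $A_z$ have modulus less than one.

Multiply \eqref{eig} by $(1-\psi)(1-\lambda(z))^{-1}\mathsf v_z$ and sum over $\alpha$. This gives $(1-\psi)\sum_\alpha\mathsf v_z\cdot\mathsf X(\alpha,\cdot)\approx0$. The sum is bounded below by a positive constant. By domination, $(1-\psi)f\approx0$ for every bounded local $f$.

Multiplying \eqref{eig} instead by the slow matrix $\psi\,(1-A_z+A_z\Pi_z)^{-1}(1-\Pi_z)$ gives $\psi\,(1-\Pi_z)\mathsf X(\alpha,\cdot)\approx0$. Hence $\mathsf X(\alpha,\cdot)\approx\Pi_z\mathsf X(\alpha,\cdot)$. The mirror-image argument applies to the variable $\alpha$, with $z'$ in place of $z$. Together they give
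\[
\mathsf X(\alpha,\beta)\approx S\,\mathsf l_{z'}(\alpha)\mathsf r_z(\beta)
\]
for a scalar function $S$ which does not depend on $\alpha,\beta$.

Put $\Psi_V(z',z)=\sum_{\alpha,\beta}V(\alpha\beta)e^{-U^*(\alpha\beta)}\mathsf l_{z'}(\alpha)\mathsf r_z(\beta)$. Then $V\approx S\Psi_V$ and $1\approx S\Psi_1$, with $\Psi_1\ge C^{-1}$. Using $z'\approx z$ and \eqref{tm}, we get
\[
V\approx\frac{\Psi_V(z',z)}{\Psi_1(z',z)}\approx\frac{\Psi_V(z,z)}{\Psi_1(z,z)}=\bar V(u(z)).
\]
Since $\tau_yz\approx z$, also $\tau_yV\approx\bar V(u(z))$, uniformly in $|y|\le\ell$. Taking $V=\eta(0)$ and averaging over $y$ gives $u_\ell(0)\approx u(z)$. Therefore $\bar V(u(z))\approx\bar V(u_\ell(0))$.\eop

The second decomposition concerns the current. By a \emph{family} we mean a finite collection $j=(j_y)$ of local functions, with $j_y$ $y$-odd. We put $\hat\jmath=\sum_y\tau_{-y}j_y$, which is $0$-odd. A family is a \emph{cycle} if $\sum_yc_yj_y=0$.

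\begin{lemma}\label{l:cur}
For every $\delta\in(0,1)$ there are local functions $F,P$, a local $0$-odd function $g$ and a family $j$ such that, with $\omega=\xi_0+\pi_0\Gamma_F$,
\begin{gather*}
\omega=\hat\jmath+g,\qquad \sum_yc_yj_y=P-\tau_1P,\qquad \sup_{0\le u\le1}\av{g^2}_u\le\delta,\\
\bar P(\rho)=0,\qquad 0\le\bar P'\le C,\qquad |\bar P'(\rho)-D|+|\av{c\omega^2}_\rho-2D\chi|\le\delta .
\end{gather*}
The constant $C$ does not depend on $\delta$.
\end{lemma}

\pf First fix $u\in(0,1)$ and give the $0$-odd functions the scalar product $\av{c\,ff'}_u$. Let $\omega_u$ be the element of least norm in $\xi_0+\cG_u$. It is orthogonal to $\cG_u$, and $\av{c\omega_u\xi_0}_u=2\chi(u)D(u)$.

By \eqref{move}, the function $\gamma=(q_1-\tau_1q_1)/c$ is $0$-odd. By \eqref{ibp}, \eqref{ins} and (G1), for local $F$ and large $n$,
\begin{gather*}
\av{c\gamma\,\pi_0\Gamma_F}_u=-2\av{q_1(\tau_nF-\tau_{-n-1}F)}_u=0,\\
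\av{c\gamma\xi_0}_u=2(1-u)\bar q_1(u)=2\chi(u)\bar q_1'(u)>0 .
\end{gather*}
In particular $\xi_0\notin\cG_u$, so $D(u)>0$. Put $d_u=D(u)/\bar q_1'(u)$. Then $\omega_u-d_u\gamma$ is orthogonal to $\R\xi_0+\cG_u$. By (CF) it is orthogonal to all closed functions.

Next, a function $\omega'$ orthogonal to $\hat\jmath$ for all cycles $j$ is closed. Indeed, take a closed path $\alpha_0,\dots,\alpha_n=\alpha_0$ of configurations on a large interval $B$, with exchanges at $x_1,\dots,x_n$. Put $\phi_i={\bf1}\{\eta_B=\alpha_i\}/\nu_u(\alpha_i)$ and $j_y=\sum_{i:x_i=y}(\phi_{i-1}-\phi_i)/c_y$. By \eqref{db} this is a cycle. The number $\av{c\omega'\hat\jmath}_u$ is twice the conditional mean, given $\eta_B=\alpha_0$, of the sum of $\omega'$ along the path. Letting $B\uparrow\Z$ proves the claim.

It follows that $\omega_u-d_u\gamma$ lies in the closure of $\{\hat\jmath:j\text{ a cycle}\}$. So there are a local $F_u$ and a cycle $j^u$ such that
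\[
g_u=\xi_0+\pi_0\Gamma_{F_u}-d_u\gamma-\hat\jmath^{\,u}
\]
satisfies $\av{g_u^2}_u<\delta$, and $\av{c(\xi_0+\pi_0\Gamma_{F_u})^2}_u$ is within $\delta$ of $2D(u)\chi(u)$. For $u\in\{0,1\}$ take $F_u=0$, $j^u=0$ and $d_u=0$; then $\av{g_u^2}_u=0$. By continuity, each $u\in[0,1]$ has a neighbourhood whose points $u'$ satisfy $\av{g_u^2}_{u'}<\delta$ and $d_u\bar q_1'(u')\le\sup D+1$.

We now glue these choices together. Take a finite smooth partition of unity $(\psi_i)$ subordinate to such neighbourhoods of points $u_i$, with $u_1=\rho$ and $\psi_1(\rho)=1$. Let $d=\sum_id_{u_i}\psi_i$. Since $\bar q_1$ is strictly increasing, there is a polynomial $\Psi(t)=\sum_n\Psi_nt^n$ with
\[
d\le\Psi'(\bar q_1)\le d+\delta\ \text{ on }[0,1],\qquad\Psi(\bar q_1(\rho))=0 .
\]
For large $k$ let $v$ be the density of $\eta$ in $[-k,k]$, and define
\[
F=\sum_i\psi_i(v)F_{u_i},\qquad
b_m=\frac1k\sum_{y=2mk+1}^{2mk+k}\tau_yq_1,\qquad
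P=\sum_n\Psi_n\,b_1\cdots b_n .
\]
By \eqref{ins}, $\bar P=\Psi(\bar q_1)$. This gives the assertions about $\bar P$, with $C\delta$ in place of $\delta$. Moreover,
\[
b_1\cdots b_n-\tau_1(b_1\cdots b_n)=\sum_{m=1}^n\Big(\prod_{l<m}\tau_1b_l\prod_{l>m}b_l\Big)\frac1k\sum_{y=2mk+1}^{2mk+k}c_y\tau_y\gamma ,
\]
and the product in parentheses does not depend on $\eta(y),\eta(y+1)$. This defines a family $j'$ with $\sum_yc_yj'_y=P-\tau_1P$. For large $k$ each $\psi_i(v)j^{u_i}$ is a cycle, because $v$ is invariant under the exchanges involved. Put $j=j'+\sum_i\psi_i(v)j^{u_i}$ and $g=\omega-\hat\jmath$.

Let $k\to\infty$. Block averages converge in $L^2(\nu_u)$, uniformly in $u$. The exchange at $0$ changes only two translates of $v$, each by $O(1/k)$. Hence, in $L^2(\nu_u)$ and uniformly in $u$,
\[
\omega\to\xi_0+\sum_i\psi_i(u)\pi_0\Gamma_{F_{u_i}},\qquad
g\to\sum_i\psi_i(u)g_{u_i}+\big(d(u)-\Psi'(\bar q_1(u))\big)\gamma .
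\]
For large $k$ all assertions hold with $C\delta$ in place of $\delta$, which suffices.\eop

Given $\delta$, define the corrected height $\tilde h(x)=h(x)-\tau_xF$, and write $(\tilde h,\varphi)=\sum_x\varphi(x)\tilde h(x)$ for rapidly decreasing $\varphi$. Let $\varphi^*(x)=C(\delta)\max_{|y-x|\le C(\delta)}|\nabla\varphi(y)|$. Then
\begin{equation}\label{jump}
\pi_x(\tilde h,\varphi)=-\varphi(x)\tau_x\omega+O(\varphi^*(x)),
\end{equation}
and the error is $x$-odd. Insert $\tau_x\omega=\tau_xg+\sum_y\tau_{x-y}j_y$, and replace $\varphi(x)$ by $\varphi(x-y)$ in the $y$-th term. Multiplying by $c_x$ and summing over $x$, we obtain
\begin{equation}\label{drift}
L(\tilde h,\varphi)=-\sum_x\nabla\varphi(x)\,\tau_xP+\sum_xc_x\big(e_x-\varphi(x)\tau_xg\big),
\end{equation}
where $e_x$ is $x$-odd and $|e_x|\le\varphi^*(x)$.

\subsection{The entropy estimate}

In this subsection and the next, $\eta_0$ is an arbitrary fixed configuration, and the constants do not depend on it. Put
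\[
\cN(s)=R^2+\sum_xw(x)Eh_s(x)^2 .
\]

\begin{proposition}\label{p:ent}
There is $R_0$ such that for $R\ge R_0$,
\[
R^4\cH_R+\int_0^{R^2}s^2\,\cI_R(s)\,ds\le C\int_0^{R^2}\cN(s)\,ds .
\]
\end{proposition}

\pf Let $\Lambda_n=[-n,n]\cap\Z$, and suppress all exchanges except those inside $\Lambda_M$. As $M\to\infty$, the law of any finite set of heights converges in total variation. Also $|h_s(x)|$ is bounded by $|x|$ plus a Poisson variable. By \eqref{var} and Fatou's lemma, it suffices to treat the finite system for all large $M$.

In the finite system $h$ is a function of $\eta$. For $s>0$ the law $\mu=\mu_s$ charges exactly the configurations with the initial number of particles. Let $\nu$ be the measure $\nu_\rho$ conditioned on the frozen sites, and let $f=\mu/\nu$. Let $f_n$ be the corresponding density of the marginals on $O_n=\Lambda_M\setminus\Lambda_n$, with $f_n=1$ for $n\ge M$. We work with the entropy of $\Lambda_n$ \emph{conditioned on its exterior},
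\[
\cE_n=\mu\big(\log(f/f_n)\big).
\]
It is nondecreasing in $n$ and at most $Cn$. The dissipation at an active bond is
\[
\cD_x=-\mu(c_x\pi_x\log f)=\tfrac12\sum_\eta(\mathsf m_x-\mathsf m_x^*)\log(\mathsf m_x/\mathsf m_x^*)\ \ge\ I_x .
\]
It also dominates a constant multiple of $\nu((\pi_x\sqrt f)^2)$. If we condition $\mu$ on a set of sites not containing $x,x+1$, the conditional dissipations average to $\cD_x$. Put $\cD=\sum_xw(x)\cD_x$.

\medskip\noindent\emph{Step 1: a lower bound.} Let $B=[-R,R]\cap\Z$, and let $\cH(s)$ be the relative entropy of the marginal of $\mu_s$ on $B$ with respect to $\nu_\rho$. For $2R\le n\le M$, split $\cE_n$ by the chain rule into the contributions of $B$ and of $\Lambda_n\setminus B$. The first is at least $\cH(s)-C$, by (G2) and convexity. Given the sites in $O_n\cup B$, the number of particles in $\Lambda_n\setminus B$ is fixed under $\mu$. By (G3), the second contribution is thus at least $\frac12\log R-C$. Hence, for a suitable $C_0$ and all $n\ge2R$,
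\[
\cE_n':=\cE_n-\tfrac12\log R+C_0\ge\cH(s)\ge0 .
\]
Define
\[
\cE=\frac1R\sum_{n\ge2R}w(n)\cE_n',\qquad\text{so that}\qquad C^{-1}\cH(s)\le\cE\le CR .
\]

\noindent\emph{Step 2: the entropy flux.} We have
\[
\frac d{ds}\cE_n=\sum_x\big(-\cD_x-\mu(c_x\pi_x\log f_n)\big).
\]
For a bond inside $\Lambda_n$ the summand is $-\cD_x$. For $|x|>n+r$, the quantity $-\mu(c_x\pi_x\log f_n)$ is the dissipation of the marginal on $O_n$. It is at most $\cD_x$ by the log-sum inequality, so the summand is nonpositive.

For the boundedly many remaining bonds we claim that, with $n'=n+r+1$,
\begin{equation}\label{flux}
|\mu(c_x\pi_x\log f_n)|\le C\cD_x+C\sqrt{\cD_x(\cE_{n'}-\cE_n)} .
\end{equation}
Condition on the sites in $O_{n'}$. Let $\mu'$ be the conditional law and $d$ its dissipation at $x$. The function $\phi=f_n/f_{n'}$ is the conditional density of the boundedly many sites in $O_n\setminus O_{n'}$, and $\pi_x\log f_n=\pi_x\log\phi$. The relative entropy $\mathsf s$ of $\phi$ is at most $C$ and has mean $\cE_{n'}-\cE_n$. By Pinsker's inequality and (G2), $|\phi-1|\le C\sqrt{\mathsf s}$ everywhere.

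Let $\alpha$ be a configuration of these sites together with $x,x+1$. Put $b=\mu'(c_x{\bf1}_\alpha)$ and $b'=\mu'(c_x{\bf1}_{\alpha^x})$. These numbers vanish together, so assume $b\ge b'>0$. The pair $\{\alpha,\alpha^x\}$ contributes $(b-b')\log(\phi(\alpha^x)/\phi(\alpha))$. Both values of $\phi$ are at least $b'/C$. Treating the cases $\phi\ge1/2$ and $\phi<1/2$ separately, we see that both values satisfy
\[
|\log\phi|\le C|\phi-1|(1+|\log b'|)\le C\sqrt{\mathsf s}\,\big(1+|\log b|+\log(b/b')\big).
\]
By the log-sum inequality, $d\ge(b-b')\log(b/b')\ge(b-b')^2/b$. The absolute value of the contribution is therefore at most
\[
C\sqrt{\mathsf s}\,\big(\sqrt{db}\,(1+|\log b|)+d\big)\le C(\sqrt{d\,\mathsf s}+d).
\]
Summing over $\alpha$ and averaging proves \eqref{flux}.

Summation by parts and $\cE'_n\ge0$ give $\sum_{n\ge2R}w(n)(\cE_{n'}-\cE_n)\le C\cE$. Hence
\[
\frac d{ds}\cE\le-C^{-1}\cD+\frac CR\cD+\frac CR\sqrt{\cD\cE}.
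\]
For large $R$ and some constant $c_*>0$ it follows that
\begin{equation}\label{ode}
\frac d{ds}\cE\le-c_*\cD+CR^{-2}\cE .
\end{equation}

\noindent\emph{Step 3: interpolation.} We show that for all real $0<\ell\le R$,
\begin{equation}\label{hwi}
\cE\le C\big(\ell^2\cD+\ell^{-2}\cN\big).
\end{equation}
For $\ell<1$ this follows from $\cE\le CR$, so we may take $\ell$ to be an integer. For large $M$ the terms with $n>M$ contribute at most $1$ to $\cE$. Let $2R\le n\le M$.

In each interval $[2i\ell,2i\ell+\ell)$ choose a point minimizing $\mu(h(x)^2)$. Cut $\Lambda_n$ just after each chosen point that is at distance at least $\ell$ from its ends. This gives consecutive blocks $B_1,\dots,B_k$ with lengths in $[\ell,5\ell]$. The increments $\Delta_i=S_{B_i}-\rho|B_i|$ of $h$ satisfy
\begin{equation}\label{incr}
\sum_i\mu(\Delta_i^2)\le C\Big(\mu(h(n)^2)+\mu(h(-n-1)^2)+\frac1\ell\sum_{|x|\le n}\mu(h(x)^2)\Big).
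\end{equation}

By the chain rule, $\cE_n$ is the sum over $i$ of the entropies of $B_i$ given $O_n,B_1,\dots,B_{i-1}$. By (G2), replacing the reference measure in the $i$-th term by the marginal of $\nu_\rho$ costs at most $C$. After that, further conditioning only increases the term. We condition on all sites outside $B'$, where $B'=B_i\cup B_{i+1}$ for $i<k$ and $B'=B_k$ for $i=k$. This fixes the density $u$ in $B'$. Let $\mu'$ be the conditional law and $\kappa$ the corresponding canonical measure on $B'$. The $i$-th term is at most $C$ plus the mean of
\[
\Ent(\mu'|\kappa)+\log\frac{\kappa(\eta_{B_i})}{\nu_\rho(\eta_{B_i})}.
\]
By (LS), the first part has mean at most $C\ell^2\sum_{x,x+1\in B'}\cD_x$.

For the second part, suppose first that $u\in[\rho/2,(1+\rho)/2]$. Write $\kappa$ as $\nu_u$ conditioned on the exterior and on $S_{B'}$. By (G2) and (G3), $\kappa(\eta_{B_i})\le C\nu_u(\eta_{B_i})$ for $i<k$, and $\kappa(\eta_{B_k})\le C\sqrt\ell\,\nu_u(\eta_{B_k})$. Using (G3) again, with $\Delta_{k+1}=0$, we get
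\[
\log\frac{\kappa(\eta_{B_i})}{\nu_\rho(\eta_{B_i})}\le C+\frac C\ell(\Delta_i^2+\Delta_{i+1}^2)+\tfrac12{\bf1}_{\{i=k\}}\log\ell .
\]
For the other values of $u$ the same inequality holds, because its left side is at most $C\ell$ and $\Delta_i^2+\Delta_{i+1}^2\ge\ell^2/C$.

The logarithm occurs only once, and $\log\ell\le\log R$. Therefore
\[
\cE_n'\le C\ell^2\sum_{-n\le x<n}\cD_x+\frac{Cn}\ell+\frac C\ell\sum_i\mu(\Delta_i^2).
\]
Insert \eqref{incr} and sum with the weights $w(n)/R$. This proves \eqref{hwi}.

\medskip
Finally, for $s\le R^2$, \eqref{ode} gives $\frac d{ds}(s^2\cE)\le-c_*s^2\cD+Cs\cE$. Apply \eqref{hwi} with $\ell$ a sufficiently small constant times $\sqrt s$. We get
\[
\frac d{ds}(s^2\cE)\le-\tfrac12c_*s^2\cD+C\cN,
\]
and integration over $[0,R^2]$ completes the proof.\eop

\subsection{The energy estimate}

We first need a rough bound on the current.

\begin{lemma}\label{l:tail}
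For $m\ge1$, $R\ge1$ and $s\le R^2$, we have $\|J_s(0)\|_m\le C(m)R^{3/2}$.
\end{lemma}

\pf We may assume that $R$ is large. Let $k=\lceil R\rceil$ and $S=\sum_{x=0}^{k-1}J_s(x)$, so that $|J_s(0)-S/k|\le k$. By the finite speed of propagation in the graphical construction, suppressing the exchanges outside $[-CR^2,CR^2]$ changes $S$ with probability at most $e^{-R^2}$.

Start this finite chain from its reversible Gibbs measure. Then $S=\cM+\int_0^s\sum_{x=0}^{k-1}c_x\xi_x\,ds'$, where the martingale term satisfies $Ee^{a\cM}\le e^{Ca^2R^3}$ for $|a|\le1$. Time reversal changes the sign of $S$ and preserves the integral. So $2S$ is a difference of two variables distributed as $\cM$, and
\[
P(|S|>y)\le4e^{-y^2/(CR^3)},\qquad 0\le y\le R^3 .
\]
By (G2), starting from a fixed configuration multiplies this bound by at most $e^{CR^2}$. Taking $y$ to be a large multiple of $R^{5/2}$ gives $P(|J_s(0)|>CR^{3/2})\le Ce^{-R^2}$. On the exceptional event we use that $|J_s(0)|$ is bounded by a Poisson variable of mean $CR^2$.\eop

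Fix $\delta<\min(1,D)$ and the objects of Lemma \ref{l:cur}. For $\eps>0$ let $\ell=\lfloor\eps R\rfloor$, and put
\[
\kk(x)=\frac1\ell\Big(1-\frac{|x|}\ell\Big)_+,\qquad
Y(y)=\sum_x\kk(x-y)\tilde h(x),\qquad
\cW(s)=\sum_yw(y)\mu_s(Y(y)^2).
\]

\begin{proposition}\label{p:en}
If $\eps\le\eps(\delta)$, $R\ge R(\delta,\eps)$ and $t\le R^2$, then
\[
\cW(R^2)\le C\cW(t)+C\delta R^2\int_t^{R^2}\cI_R(s)\,ds+C(\delta,\eps)R^2 ,
\]
where $C$ depends on neither $\delta$ nor $\eps$.
\end{proposition}

\pf Let $Q(y)=\sum_x\kk(x-y)\tau_xP$. By \eqref{drift},
\begin{equation}\label{LY}
LY(y)=Q(y+1)-Q(y)+\sum_xc_xe_x-\sum_x\kk(x-y)c_x\tau_xg .
\end{equation}
We have $|\pi_xY(y)|\le C(\delta)\ell^{-1}$ and $|e_x|+|\pi_x\nabla Y(y)|\le C(\delta)\ell^{-2}$. All three quantities vanish for $|x-y|>2\ell$. In particular,
\[
\frac d{ds}\cW\le2\sum_yw(y)\mu\big(Y(y)LY(y)\big)+C(\delta)R/\ell .
\]
Put $\bar I(y)=\ell^{-1}\sum_{|x-y|\le C(\delta)\ell}I_x$, with a range that includes all bonds used below. If $\eps$ is small, then $\sum_yw(y)\bar I(y)\le C(\delta)\cI_R$. We treat the three parts of \eqref{LY} in turn, often omitting the argument $y$.

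\medskip\noindent\emph{The gradient part.} After summation by parts its contribution is $-2\sum_yw(y)\mu(\Xi Q)$, where
\[
\Xi=\nabla Y(y)+Y(y-1)\nabla w(y)/w(y).
\]
Put $v=u_\ell(y)-\rho$, $\Phi=\bar P(\rho+v)$ and $\iota=(\ell^2\bar I+1/\ell)^{1/2}$. The function $\nabla Y$ is an average of translates of $\eta(0)-\rho-F+\tau_{-1}F$. So, by Lemma \ref{l:rep}, both $\nabla Y-v$ and $Q-\Phi$ are translates by $y$ of negligible functions, with constants depending on $\delta$. If $G$ is either of them and $\sum_x\sup|\pi_xf|\le C(\delta)/\ell$, then \eqref{static} gives
\begin{equation}\label{test}
|\mu(Gf)|\le C(\delta)(\iota\|f\|+\iota^2).
\end{equation}
Both $f=\nabla Y-v$ and $f=\Xi$ are admissible. Taking $f=G=\nabla Y-v$ gives $\|\nabla Y-v\|\le C(\delta)\iota$, and hence
\[
\|\Xi-v\|\le C(\delta)\iota+CR^{-1}\|Y(y-1)\| .
\]
Since $\bar P(\rho)=0$, $0\le\bar P'\le C$ and $\bar P'(\rho)>0$, we have $v\Phi\ge C^{-1}\Phi^2+C(\delta)^{-1}v^2$. Taking $G=Q-\Phi$ and $f=\Xi$ in \eqref{test}, we obtain
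\begin{align*}
-\mu(\Xi Q)&\le-\mu(v\Phi)+\|\Phi\|\,\|\Xi-v\|+C(\delta)\big(\iota\|v\|+\iota\|\Xi-v\|+\iota^2\big)\\
&\le CR^{-2}\|Y(y-1)\|^2+C(\delta)(\ell^2\bar I+1/\ell).
\end{align*}

\noindent\emph{The part with $e_x$.} By \eqref{static},
\[
\sum_x|\mu(c_xe_xY)|\le C(\delta)\big(\ell^{-1}\bar I^{1/2}\|Y\|+\ell^{-2}\big)
\le R^{-2}\|Y\|^2+C(\delta)\big(R^2\ell^{-2}\bar I+\ell^{-2}\big).
\]

\noindent\emph{The part with $g$.} Let $S=\sum_x\kk(x-y)\tau_xg^2$. By \eqref{static} and the Schwarz inequality,
\[
\sum_x\kk(x-y)|\mu(c_x\tau_xg\,Y)|\le\delta R^2\sum_x\kk(x-y)I_x+\frac{C}{\delta R^2}\,\mu(Y^2S)+\frac{C(\delta)}\ell .
\]
Apply Lemma \ref{l:rep} to $g^2$, with a fixed large block length depending only on $\delta$. Since $\sup_u\av{g^2}_u\le\delta$, we find that $S$ is at most $2\delta$ plus a divergence whose coefficients are bounded by $C(\delta)/\ell$ and vanish for $|x-y|>2\ell$. Using \eqref{static} with $f=\min(|Y|,R^{8/5})^2$, we get
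\begin{align*}
\mu(Y^2S)&\le2\delta\|Y\|^2+C(\delta)\big(R^{8/5}\bar I^{1/2}\|Y\|+R^{8/5}/\ell+\mu(Y^2;|Y|>R^{8/5})\big)\\
&\le3\delta\|Y\|^2+C(\delta)\big(R^{16/5}\bar I+R^{8/5}/\ell+\mu(Y^2;|Y|>R^{8/5})\big).
\end{align*}
Now $|Y(y)|\le|J_s(0)|+|y|+\ell+C(\delta)$, and $8/5>3/2$. So Lemma \ref{l:tail} with large $m$ shows that $\sum_yw(y)\mu(Y^2;|Y|>R^{8/5})\le C(\delta)$.

\medskip
Adding the three parts, we have for $s\le R^2$
\[
\frac d{ds}\cW\le\frac C{R^2}\cW+\Big(C\delta R^2+C(\delta)\big(\ell^2+R^2\ell^{-2}+R^{6/5}\big)\Big)\cI_R+C(\delta)\frac R\ell .
\]
For small $\eps$ and large $R$, the coefficient of $\cI_R$ is at most $C\delta R^2$. Gronwall's inequality finishes the proof.\eop

\subsection{Proof of Theorem \ref{th:est}}

Let $\eta_0\in\cQ$ and $m(t)=\sup_{s\le t}\sup_xEJ_s(x)^2$. Trivially $m(t)\le C(t+t^2)$. By \eqref{Q}, $Eh_s(x)^2\le2m(s)+C|x|$.

Put $b=m(R^2)+R$ and let $\theta\in(0,1)$. We apply Propositions \ref{p:ent} and \ref{p:en} conditionally on $\eta_0$ and take expectations. For $R\ge R_0$ the first gives
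\begin{equation}\label{apri}
E\cH_R\le Cb/R,\qquad E\int_{\theta R^2}^{R^2}\cI_R(s)\,ds\le C\theta^{-2}b/R .
\end{equation}
The second, with $t=\theta R^2$, then gives
\[
E\cW(R^2)\le CR\big(m(\theta R^2)+\delta\theta^{-2}b\big)+C(\delta,\eps)R^2 .
\]

Let $\eps\le\eps_1\le1/2$. For $0\le y\le\eps_1R$,
\[
|h(0)|\le|Y(y)|+\sum_x\kk(x-y)|h(x)-h(0)|+C(\delta).
\]
By the entropy inequality and (G3),
\begin{equation}\label{osc}
E(h_{R^2}(x)-h_{R^2}(0))^2\le C|x|(1+E\cH_R),\qquad|x|\le R .
\end{equation}
Squaring the bound on $|h(0)|$ and averaging over $y$, we obtain
\[
EJ_{R^2}(0)^2\le\frac{C_1}{\eps_1}m(\theta R^2)+C_1\Big(\frac\delta{\eps_1\theta^2}+\eps_1\Big)b+C(\delta,\eps,\eps_1)R ,
\]
where $C_1\ge1$ does not depend on $\eps_1,\theta,\delta,\eps$.

Choose the parameters in this order: $\eps_1=1/(4C_1)$; then $\theta$ with $C_1\sqrt\theta/\eps_1\le1/4$; then $\delta$ with $C_1\delta/(\eps_1\theta^2)\le1/4$; then $\eps$. Condition \eqref{Q} is translation invariant, so the resulting bound holds at every site. For bounded times we use $m(t)\le C(t+t^2)$. Thus, for all $t$,
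\[
m(t)\le\frac{m(\theta t)}{4\sqrt\theta}+\frac12m(t)+C\sqrt t .
\]
For any $t_1$, the finite number $m^*=\sup_{0<t\le t_1}m(t)/\sqrt t$ therefore satisfies $m^*\le\frac34m^*+C$. Hence $m(t)\le C\sqrt t$.

Now $b\le CR$, and \eqref{apri} gives $E\cH_R\le C$; for $R<R_0$ this follows from (G2). It also gives
\begin{equation}\label{fisher}
E\int_{\theta R^2}^{R^2}\cI_R(s)\,ds\le C\theta^{-2},\qquad R\ge R_0,\ 0<\theta<1 .
\end{equation}
The last bound of the theorem follows from \eqref{osc}, translated, when $\sqrt t\ge\max(R_0,|x-y|)$. In the other cases it follows from \eqref{Q} and the bound on the currents.\eop

We record two consequences. By the last bound of the theorem, $\eta_s\in\cQ$ uniformly in $s$. The Markov property and the bound on the currents then give
\begin{equation}\label{hold}
\|h^T_t(x)-h^T_s(y)\|_2\le C\big(|t-s|^{1/4}+|x-y|^{1/2}+T^{-1/4}\big).
\end{equation}
Secondly, for every local $V$, all $x$ and all $s<t$,
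\begin{equation}\label{occ}
\Big\|\int_s^t\big(\tau_xV(\eta_{s'})-\bar V(\rho)\big)\,ds'\Big\|_2\le C(V)(t-s)^{3/4}.
\end{equation}
To prove \eqref{occ} we may assume $x=0$ and $t-s\ge R_0^2$. Suppose $s\ge t/2$, and apply Lemma \ref{l:rep} with $\ell=\lceil\sqrt{t-s}\,\rceil$. By Lemma \ref{l:fb} and \eqref{fisher} with $R=\sqrt t$, the divergence contributes at most $C\sqrt{(t-s)\ell}$. The remaining terms contribute at most $C(t-s)/\sqrt\ell$, because $E(u_\ell(0)-\rho)^2\le C/\ell$ at all times. The case $s<t/2$ follows by summing over dyadic intervals.

\subsection{Proof of Theorem \ref{th:ew}}

Put $N=\sqrt T$. Fix $t>0$, $x_0\in\R$, $\theta<t/2$ and a small $\delta$, and let $R=\sqrt{Tt}$. For $\theta T\le s\le(t-\theta)T$ define
\[
\varphi_s(x)=N^{-3/2}p_{t-s/T}(x/N-x_0).
\]
Its differences of order $k\le3$ are bounded by $C(\theta)N^{-3/2-k}w(x)$. By \eqref{hold}, the increment of $(\tilde h_s,\varphi_s)$ over this time interval differs from $Z_T(t,x_0)$ by at most $C\theta^{1/4}+o(1)$ in $L^2$. Here and below, $o(\cdot)$ and $O(\cdot)$ refer to $T\to\infty$ with $\theta,\delta$ fixed.

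By Dynkin's formula, this increment equals a martingale term $\cM$ plus the time integral of $(\tilde h_s,\partial_s\varphi_s)+L(\tilde h,\varphi_s)$. We use \eqref{drift} and apply Lemma \ref{l:rep} to $P$, with $\ell=\lfloor N^{3/4}\rfloor$. The integrand splits into four parts.

\medskip
(i) The linear part is $(h_s,\partial_s\varphi_s)-\bar P'(\rho)\sum_x\nabla\varphi_s(x)(u_\ell(x)-\rho)$. Since $u_\ell(x)-\rho=(h(x+\ell)-h(x))/\ell$, summation by parts and the heat equation turn it into
\[
\big(1-\bar P'(\rho)/D\big)(h_s,\partial_s\varphi_s)+\sum_xO\big(\ell N^{-9/2}w(x)\big)h_s(x).
\]
We have $\sum_xw(x)E|h_s(x)|\le CN^{3/2}$. So the time integral has $L^1$ norm at most $C(\theta)\delta+o(1)$.

(ii) The replacement of $\tilde h$ by $h$ contributes $O(N^{-1/2})$ to the time integral. The Taylor remainder of $\bar P$ and the error in \eqref{negl} have mean absolute value $O(1/\ell)$ at each site. They contribute $O(TN^{-3/2}/\ell)=o(1)$ in $L^1$.

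(iii) The functions $e_x$ and the divergences from Lemma \ref{l:rep} add up to a divergence with coefficients $O(\ell N^{-5/2}w(x))$. For it, $\cB=O(\ell^2/N^2)$ in Lemma \ref{l:fb}. By \eqref{fisher} its time integral tends to $0$ in $L^1$.

(iv) For the divergence with coefficients $-\varphi_s(x)\tau_xg$, inequality \eqref{occ} applied to $g^2$ gives $E\cB\le C(\theta)\delta+o(1)$. Its time integral has $L^1$ norm at most $C(\theta)\sqrt\delta+o(1)$.

\medskip
Consequently
\begin{equation}\label{appr}
\limsup_{T\to\infty}E|Z_T(t,x_0)-\cM|\le C\theta^{1/4}+C(\theta)\sqrt\delta .
\end{equation}

Let $\cM_k$ be the martingale terms corresponding to finitely many points $(t_k,x_k)$. Their jumps are given by \eqref{jump} and are $O(N^{-3/2})$. Apply \eqref{occ} to $c\omega^2$ and integrate by parts in time. This shows that the predictable covariation of $\cM_k$ and $\cM_l$ converges in $L^1$ to
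\begin{equation}\label{brack}
\av{c\omega^2}_\rho\int_\theta^{t_k\wedge t_l-\theta}p_{t_k+t_l-2s}(x_k-x_l)\,ds .
\end{equation}
Let $\cM$ now be a linear combination of the $\cM_k$, and let $\Delta_x(s)$ be its jump under the exchange at $x$. The bounded variable
\[
\exp\Big\{i\cM-\int\sum_xc_x\big(e^{i\Delta_x}-1-i\Delta_x\big)ds\Big\}
\]
has conditional mean one given $\eta_0$. The integral is bounded uniformly in $T$. It converges in $L^1$ to $-1/2$ times the variance determined by \eqref{brack}. So $(\cM_k)$ converges, in the sense of $\Rightarrow_q$, to a centered Gaussian vector with covariance \eqref{brack}. Letting $\delta\to0$ and then $\theta\to0$ in \eqref{appr} and \eqref{brack} proves (a).

For (b), write
\[
-T^{-1/4}J_{Tt}(0)=Z_T(t,0)+\cT_th_0^T(0).
\]
By \eqref{clt}, \eqref{hold} and approximation by Riemann sums, the second term converges to $\sigma\cT_t\mathsf b(0)$ in finite-dimensional distributions. By (a) the two terms are asymptotically independent. The covariance of $Z(\cdot,0)$ is the first term of \eqref{covJ}. The formula $E\mathsf b(x)\mathsf b(y)=\frac12(|x|+|y|-|x-y|)$ gives the second term.

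Since particles keep their order, $\mathsf x_t\le n$ if and only if $h_t(n)+\rho n\ge1$. For fixed $a\in\R$ and $n=\lfloor aT^{1/4}\rfloor$, Theorem \ref{th:est} shows that $T^{-1/4}(h_{Tt}(n)+J_{Tt}(0))\to0$ in $L^2$. Apply this on a fine finite grid of values of $a$, and use the tightness of $T^{-1/4}J_{Tt}(0)$. It follows that $T^{-1/4}(\rho\,\mathsf x_{Tt}-J_{Tt}(0))\to0$ in probability.\eop

\subsection{Proof of Theorem \ref{th:occ}}

By \eqref{occ}, $E(A_T(t)-A_T(s))^2\le C|t-s|^{3/2}$. This gives tightness of $A_T$ and of $X_T$.

For $0<\eps<1$ let $\ell=\lfloor\eps\sqrt T\rfloor$. We claim that
\begin{equation}\label{lbg}
\limsup_{T\to\infty}E\Big|A_T(t)-\bar V'(\rho)\int_0^t\frac{h^T_s(\eps)-h^T_s(0)}\eps\,ds\Big|\le C\sqrt\eps .
\end{equation}
Up to a factor tending to one, the integral equals $T^{-3/4}\int_0^{Tt}(u_\ell(0)-\rho)\,ds$. By \eqref{occ}, the microscopic times in $[0,\eps^2T]$ contribute at most $C\eps^{3/2}$ to each term.

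For later times we apply Lemma \ref{l:rep} to $V$. The error in \eqref{negl} and the Taylor remainder of $\bar V$ contribute $O(T^{1/4}/\ell)$, which tends to $0$. On a subinterval of $[S/2,S]$ with $S\ge\eps^2T$, the integral of the divergence has $L^2$ norm at most $C\sqrt{S\ell}$, by Lemma \ref{l:fb} and \eqref{fisher} with $R=\sqrt S$. The sum over dyadic $S\le Tt$ is at most $C\sqrt\eps\,T^{3/4}$. This proves \eqref{lbg}.

We now insert $h_s^T=Z_T(s,\cdot)+\cT_sh_0^T$ in \eqref{lbg}. The kernel $k_t(y)=-\int_0^tp_s'(y)\,ds$ is bounded and has Gaussian decay. Integration by parts gives
\begin{gather*}
B_T(t)=\int_\R k_t(y)h_0^T(y)\,dy,\\
\int_0^t\frac{\cT_sh_0^T(\eps)-\cT_sh_0^T(0)}\eps\,ds=\frac1\eps\int_0^\eps\!\!\int_\R k_t(y)h_0^T(x+y)\,dy\,dx .
\end{gather*}
By \eqref{hold}, these two expressions differ by at most $C(\sqrt\eps+T^{-1/4})$ in $L^2$.

By Theorem \ref{th:ew}(a), \eqref{hold} and approximation by Riemann sums,
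\[
\int_0^t\frac{Z_T(s,\eps)-Z_T(s,0)}\eps\,ds\ \Rightarrow_q\ \int_0^t\frac{Z(s,\eps)-Z(s,0)}\eps\,ds .
\]
By \eqref{covZ} and the heat equation, the covariance of the limit at times $t,t'$ is
\[
\chi\int_0^t\!\int_0^{t'}\frac1{\eps^2}\int_0^\eps\!\!\int_0^\eps\big(p_{|s-s'|}-p_{s+s'}\big)(x-y)\,dx\,dy\,ds'\,ds .
\]
As $\eps\to0$ this tends to
\[
\frac\chi{\sqrt{4\pi D}}\int_0^t\!\int_0^{t'}\big(|s-s'|^{-1/2}-(s+s')^{-1/2}\big)\,ds'\,ds=K^2\chi\,E\zeta_t\zeta_{t'},
\]
by \eqref{zeta}. Together with \eqref{lbg}, this proves (a).

Finally, assume \eqref{clt}. Then $B_T\Rightarrow_f\sigma\int k_t(y)\mathsf b(y)\,dy$. This is a centered Gaussian process with covariance
\[
\sigma^2\int_0^t\!\int_0^{t'}p_{s+s'}(0)\,ds'\,ds=K^2\sigma^2E\vartheta_t\vartheta_{t'},
\]
by \eqref{theta}. Since $B_T$ is a function of $\eta_0$, part (a) gives joint convergence with independent limits, and hence the limit of $A_T$. The variables $A_T(t)$ are bounded in $L^2$ and their limit is centered, so $EA_T(t)\to0$. Therefore $X_T$ has the same limit.\eop

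\end{document}
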